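\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\setlist[enumerate]{label={\normalfont(\roman*)}}
\newcommand{\A}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Phase transitions of quantum spin systems and percolation on general graphs}
\author{Claude}
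\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bounded-degree graphs on which a quantum spin system can have a thermal phase transition. All bounded finite-range quantum spin systems on a graph have a unique KMS state at every positive temperature if and only if the percolation threshold of the graph equals $1$. Their partition functions are uniformly zero-free under small complex perturbations if and only if the mean cluster size is uniformly finite for every $p<1$. This extends Araki's theorems on spin chains, with no assumption on surface energies, growth or symmetry. We also prove that the critical temperature of any bond-diluted quantum magnet tends to zero at the percolation threshold, at a nearly optimal rate.

The proofs rest on a random-cluster representation with positive weights, valid for every such Hamiltonian at every temperature. Positivity comes from a renormalization map on interactions that are non-local in imaginary time. The map fixes ordinary Hamiltonians and contracts superexponentially towards them.
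\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
For classical spin systems, percolation decides which graphs admit a phase transition. Let $G$ be an infinite connected graph of bounded degree, with Bernoulli edge percolation threshold $p_c(G)$. If $p_c(G)<1$, the Ising model on $G$ orders at low temperature. If $p_c(G)=1$, disagreement percolation gives a unique Gibbs measure for every bounded finite-range interaction \cite{vdB,vdBM,Hag}. We show that the same dichotomy holds for non-commuting interactions.

A \emph{quantum spin system on $G$} consists of a copy of $\mathbb C^d$ at each vertex, a family $\EE$ of non-empty vertex sets of uniformly bounded diameter, called \emph{bonds}, and a self-adjoint operator $h_e$ with $\|h_e\|\le1$ supported on each $e\in\EE$. For finite $B\subset\EE$ put $H_B=\sum_{e\in B}h_e$. Throughout, $\tr$ is the normalized trace.

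\begin{theorem}\label{thm:unique}
For an infinite connected graph $G$ of bounded degree, the following are equivalent:
\begin{enumerate}
\item $p_c(G)=1$;
\item every quantum spin system on $G$ has exactly one KMS state at every inverse temperature $\beta\in(0,\infty)$.
\end{enumerate}
\end{theorem}

The theorem applies, for instance, to every bounded-degree tree of branching number one \cite{Lyo}. One such tree is the comb, obtained by attaching a copy of $\Z$ to each vertex of $\Z$. To our knowledge, uniqueness for general quantum interactions was not known even there.

Analyticity is governed by a uniform version of the same condition. Let $\mathcal C_x$ be the percolation cluster of $x$, and put $\chi(p)=\sup_x\E_p|\mathcal C_x|$.

\begin{theorem}\label{thm:zeros}
For a graph $G$ of bounded degree, the following are equivalent:
\begin{enumerate}
\item $\chi(p)<\infty$ for every $p<1$;
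\item for every quantum spin system on $G$ and every $\beta>0$ there is $\zeta>0$ such that
\begin{equation}\label{eq:zerofree}
\tr\exp\Big(-\sum_{e\in B}(\beta h_e+g_e)\Big)\ne0
\end{equation}
for all finite $B\subset\EE$ and all operators $g_e$ supported on $e$, not necessarily self-adjoint, with $\|g_e\|\le\zeta$.
\end{enumerate}
\end{theorem}

Under these conditions, Vitali's theorem shows that every pointwise limit of the functions $|B|^{-1}\log\tr e^{-\beta H_B}$ is real-analytic in $\beta>0$. Condition (i) holds on trees of uniformly subexponential growth and on the Sierpi\'nski gasket (Example~\ref{ex}).

Our estimates are quantitative, so they also give information on graphs such as $\Z^2$ and $\Z^3$.

\begin{theorem}\label{thm:dilute}
Let $G$ be an infinite connected graph of bounded degree with $p_c=p_c(G)<1$, and fix $d$. Retain each edge independently with probability $p_c+e^{-L}$. There are $c,L_0>0$ such that for $L\ge L_0$ the following holds almost surely. Every quantum spin system whose bonds are single vertices and retained edges has a unique KMS state for all $\beta\le cL/\log^2L$.
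\end{theorem}

The diluted Ising model orders once $\beta\ge L/2+O(1)$, so the bound is optimal up to the factor $\log^2L$.

\subsection{Random-cluster setting and results}\label{ss:setting}
No metric is needed from now on. Let $V$ be a finite or countable set of sites and $\EE$ a family of bonds. Assume that each bond has at most $k$ sites, and that each site lies in at most $\Delta$ bonds. Under $\Prob_p$, each bond is open independently with probability $p$. Two sites are connected if a chain of overlapping open bonds joins them.

For $q\in(0,1)$ and finite $\eta\subset\EE$, define
\begin{equation}\label{eq:W}
W(\eta)=\sum_{F\subset\eta}(-q)^{|\eta\setminus F|}\tr e^{-\beta H_F}.
\end{equation}
Then $W$ is multiplicative over the connected components of $\eta$, and
\[
\tr e^{-\beta H_B}=\sum_{\eta\subset B}q^{|B\setminus\eta|}W(\eta).
\]
If the $h_e$ commute, then $W(\eta)=\tr\prod_{e\in\eta}(e^{-\beta h_e}-q)$. This is positive for $q<e^{-\beta}$, and one obtains a representation of Fortuin--Kasteleyn type \cite{FK}. We prove that positivity survives without commutativity.

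\begin{theorem}\label{thm:rc}
There is $c=c(d,k,\Delta)$ such that the following holds for every $\beta>0$, with
\[
q=\exp\big(-c(1+\beta)\log^2(2+\beta)\big),\qquad p=1-q^4.
\]
\begin{enumerate}
\item $W(\eta)>0$ for every finite $\eta\subset\EE$.
\item If all clusters are $\Prob_p$-almost surely finite, there is a unique KMS state $\varphi$ at inverse temperature $\beta$. For observables $A,A'$ supported on disjoint finite sets $X,X'$,
\[
|\varphi(AA')-\varphi(A)\varphi(A')|\le M^{|X|+|X'|}\|A\|\|A'\|\,\Prob_p(X\leftrightarrow X'),
\]
where $M=M(d,k,\Delta,\beta)$.
\item If $\sup_x\E_pe^{a|\mathcal C_x|}<\infty$ for some $a>0$, then \eqref{eq:zerofree} holds for some $\zeta>0$.
\end{enumerate}
\end{theorem}

Part (i) assumes no mixing property. It holds at critical points and in ordered phases, and for Hamiltonians with a sign problem. We make no claim that the weights can be computed efficiently.

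The idea of the proof is that $W(\eta)$ is the partition function of $H_\eta$ with an extra interaction that is weak per site but non-local in imaginary time. We construct a renormalization map on such interactions that preserves the partition function. It fixes the instantaneous self-adjoint interactions, and it roughly squares the distance to them. The orbit therefore converges to an ordinary Hamiltonian, whose partition function is positive (Theorem~\ref{thm:pos}).

\subsection{Related results}

\subsubsection{Quantum systems at all temperatures}
Araki \cite{A69} proved analyticity and exponential clustering for translation-invariant finite-range chains. His method needs the complex-time evolution to be entire, which fails in higher dimensions \cite{Bou}. Araki \cite{A75}, Sakai \cite{Sak} and Kishimoto \cite{Kis} proved uniqueness of the KMS state under bounded surface energy. That hypothesis fails on the comb, where a finite set containing $n$ vertices of the backbone has at least $n$ boundary edges.

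For long-range chains, Kimura and Kuwahara \cite{KK} proved clustering at all temperatures, and Scandi and Alhambra \cite{SA} recently proved analyticity under translation invariance and bounded surface energy. Our theorems remove the geometric and invariance assumptions, but they concern finite-range interactions only. On general graphs, quantum Gibbs states are now known to be approximate Markov networks at every temperature \cite{NK}. We do not use this: our percolation arguments require an exact factorization across cutsets of arbitrary size.

\subsubsection{Graphical representations}
Positive representations are known for Hamiltonians with a special sign structure, such as the transverse-field Ising model \cite{AKN} and certain antiferromagnets \cite{ANa}. Weights of the form \eqref{eq:W} with $q=1$ are standard in weak-coupling polymer expansions, where only their modulus matters; see for example \cite{MW}. The exchange of two independent configurations in Section~\ref{s:decay} is adapted from van den Berg \cite{vdB}. For classical ferromagnets, sharper forms of Theorem~\ref{thm:dilute} are in \cite{Geo,ACCN}.

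\subsubsection{Methods}
Our iteration is a Newton scheme of Kolmogorov type \cite{Kol}, and the terms it removes are redundant perturbations in Wegner's sense \cite{Weg}. Trading imaginary time for filtered real-time evolution is a familiar device \cite{Has,CKG}. In Section~\ref{s:norms} we use Voiculescu's free difference quotient \cite{Voi}.

\subsection{Open questions}

\begin{question}
Does Theorem~\ref{thm:rc} hold with $q=e^{-c(1+\beta)}$, as it does for commuting interactions?
\end{question}

\begin{question}
Is there a version for long-range interactions in which a weak bond $e$ is open with probability $O(\|h_e\|)$?
\end{question}

\subsection{Organization of the paper}
Section~\ref{s:prelim} sets up the imaginary-time formalism, and Section~\ref{s:norms} introduces the norms. The renormalization map is constructed in Section~\ref{s:ren}. Theorems~\ref{thm:unique}, \ref{thm:dilute} and \ref{thm:rc}(i),(ii) are proved in Section~\ref{s:decay}, and the statements about zeros in Section~\ref{s:zeros}.

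\section{Notation and preliminaries}\label{s:prelim}

We work in the setting of Section~\ref{ss:setting}. Let $\A$ be the quasi-local algebra, $\A(X)$ the subalgebra supported on $X\subset V$, and $\A_n$ the $n$-th projective tensor power of $\A$. The dynamics $\alpha_t=e^{t\delta}$ is given on local observables by $\delta A=i\beta\sum_e[h_e,A]$. Since $\beta$ is absorbed in $\delta$, ``KMS state'' will mean a KMS state for $\alpha$ at inverse temperature $1$. The dynamics and at least one KMS state exist \cite[Section~6.2]{BR}. In Sections~\ref{s:norms} and~\ref{s:ren}, $C$ denotes absolute constants.

\subsection{Imaginary-time correlation functions}
Fix a KMS state $\varphi$. By a theorem of Araki \cite{A68}, the function $\varphi(\alpha_{t_1}A_1\cdots\alpha_{t_n}A_n)$ extends continuously to the tube
\[
\operatorname{Im}t_1\le\dots\le\operatorname{Im}t_n\le\operatorname{Im}t_1+1.
\]
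The extension is holomorphic in the interior and bounded by $\prod_j\|A_j\|$. For $0\le\tau_1<\dots<\tau_n<1$, denote its value at $t_j=i\tau_j$ by $\av{A_1(\tau_1)\cdots A_n(\tau_n)}$.

The symbols $A_j(\tau_j)$ are called \emph{legs}. They may be written in any order, since the order of the operators is determined by their times. We regard times as points of $\mathbb T=\mathbb R/\Z$. Araki's theorem and the KMS condition give the following properties.
\begin{enumerate}[label={\normalfont(P\arabic*)}]
\item The bracket is invariant under a common rotation of all times. Replacing each leg $A(\tau)$ by $A^*(-\tau)$ conjugates it.
\item The bracket is continuous while the times are distinct. When two neighbouring legs approach a common time, they merge into one leg carrying their product, with the earlier operator on the left.
\item The function $u+it\mapsto\av{(\alpha_{-t}A)(u)\,B_1(s_1)\cdots B_m(s_m)}$ is holomorphic for $u\notin\{s_1,\dots,s_m\}$.
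\end{enumerate}

\subsection{Insertions}
An \emph{insertion} is a sequence $\Theta=(\Theta_n)_{n\ge0}$ with $\Theta_0\in\mathbb C$, $\Theta_n\in L^1(\mathbb T^n;\A_n)$ and $|\Theta|:=\sum_n\int\|\Theta_n\|<\infty$. We call $\Theta_n$ its component of \emph{order} $n$. Insertions form a Banach algebra under the tensor product.

Placing the $l$-th tensor factor of $\Theta_n(\tau)$ at time $\tau_l$, integrating, and summing over $n$ defines $\av\Theta$, with $|\av\Theta|\le|\Theta|$. This number does not depend on how the legs are labelled. Inside a bracket we may therefore compute as if insertions commuted.

An insertion is \emph{stationary} if it depends only on differences of times. Let $\theta$ be the antilinear multiplicative involution that takes the adjoint of each leg and reverses its time. We call $\Theta$ \emph{real} if $\theta\Theta=\Theta$. For $A\in\A$, let $\bar A$ be the constant insertion of order one with value $A$.

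For a finite system, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\av{e^{\bar A}}=\tr e^{-\beta H_\EE+A}\big/\tr e^{-\beta H_\EE}.
\end{equation}
In general, for $U=U^*\in\A$ the number $\av{e^{\bar U}}$ is the squared norm of Araki's perturbed vector, which is non-zero; see \cite{A73} or \cite[Section~5.4.1]{BR}. Hence
\begin{equation}\label{eq:araki}
\av{e^{\bar U}}>0\qquad(U=U^*\in\A).
\end{equation}
For such $U$, put $\av{\,\cdot\,}_U=\av{\,\cdot\;e^{\bar U}}$. Let $\alpha^U$ be the dynamics generated by $\delta_U=\delta-i[U,\cdot\,]$.

\begin{lemma}\label{lem:pert}
Properties {\normalfont(P1)--(P3)} hold for $\av\cdot_U$ and $\alpha^U$. For $A$ in the domain of $\delta$, and away from the times of the other legs,
\begin{equation}\label{eq:SD}
\partial_u\av{A(u)\cdots}_U=\av{(i\delta_UA)(u)\cdots}_U.
\end{equation}
\end{lemma}

\begin{proof}
Property (P1) holds because $e^{\bar U}$ is real and stationary, and (P2) follows by dominated convergence. For $U=0$, \eqref{eq:SD} is the Cauchy--Riemann equation in (P3). When $A(u)$ crosses a leg $U(s)$, the bracket jumps by the bracket in which these two legs are replaced by $[U,A](s)$. Integrating over the times of the legs of $\bar U^m$ gives
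\[
\partial_u\av{A(u)\cdots\bar U^m}=\av{(i\delta A)(u)\cdots\bar U^m}+m\av{[U,A](u)\cdots\bar U^{m-1}}.
\]
Dividing by $m!$ and summing yields \eqref{eq:SD}. Applied to $\alpha^U_{-t}A$, this is the Cauchy--Riemann equation needed for (P3). General $A$ follow by density.
\end{proof}

\section{Analytic norms}\label{s:norms}

We measure the locality of an operator by its stability when all single-site generators are perturbed by small free variables. This avoids any assumption on the growth of the graph.

\subsection{Lifts}
Let $(\sigma_z)_{z\in I}$ be the family of all single-site matrix units, and let $(\xi_z)_{z\in I}$ be free symbols. For $0<r\le1$, let $\FF_r$ be the Banach algebra of series in the words $a_0\xi_{z_1}a_1\cdots\xi_{z_m}a_m$ with $a_j\in\A$. Thus an element $f$ has coefficients $f_{z_1\dots z_m}\in\A_{m+1}$, and
\[
|f|_r=\sum_{m\ge0}r^m\sum_{z_1,\dots,z_m}\|f_{z_1\dots z_m}\|.
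\]
On the $n$-th projective tensor power of $\FF_r$, the norm likewise has the form $|F|_r=\sum_mc_m(F)r^m$, where $c_m(F)\ge0$ and $m$ is the total degree in $\xi$. Write $F^\circ\in\A_n$ for the term of degree zero.

Put $X_z=\sigma_z+\xi_z$. Let $\PP_r^n$ be the closed span of the $n$-fold tensor products of polynomials in the $X_z$ with complex coefficients. A \emph{lift} of $S\in\A_n$ is an element $F\in\PP^n_r$ with $F^\circ=S$. Define
\[
\|S\|_r=\inf\{|F|_r:\ F\in\PP_r^n\text{ is a lift of }S\}\in[0,\infty].
\]

The tensors with $\|S\|_r<\infty$ form a separable Banach space, namely a quotient of $\PP_r^n$. We have $\|S\|\le\|S\|_{r'}\le\|S\|_r$ for $r'\le r$, and $\|S\otimes S'\|_r\le\|S\|_r\|S'\|_r$. The norm does not increase when we permute the factors, multiply two factors, or take adjoints of all factors. Expanding in products of matrix units gives
\begin{equation}\label{eq:local}
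\|A\|_1\le(2d^2)^{|X|}\|A\|\qquad(A\in\A(X)).
\end{equation}
Here and below, $\|\cdot\|_1$ means $\|\cdot\|_r$ with $r=1$.

\subsection{Commutators}
For $S\in\A_m$ and $S'\in\A_n$, let $[S,S']_{j,l}\in\A_{m+n-1}$ be obtained from $S\otimes S'$ by replacing the $j$-th factor of $S$ and the $l$-th factor of $S'$ by their commutator. Let $D_z^l$ denote $[\sigma_z,\cdot\,]$ acting on the $l$-th factor.

\begin{lemma}\label{lem:comm}
Let $r'<r$ and $\|S\|_r<\infty$. There are numbers $a_{j,z}\ge0$ with $\sum_{j,z}a_{j,z}\le2\|S\|_r/(r-r')$ such that, for all $S'$, $j$ and $l$,
\[
\|[S,S']_{j,l}\|_{r'}\le\sum_za_{j,z}\|D^l_zS'\|_{r'}.
\]
\end{lemma}

\begin{proof}
Let $S\in\A_m$, and take a lift $F$ with $|F|_r\le2\|S\|_r$. Define $\partial_{j,z}F$ by splitting the $j$-th factor into two at an occurrence of $\xi_z$, deleting that occurrence, and summing over occurrences. Put $a_{j,z}=|\partial_{j,z}F|_{r'}$. Then
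\[
\sum_{j,z}a_{j,z}\le\sum_NNc_N(F)(r')^{N-1}\le|F|_r/(r-r').
\]
On a single factor, $\partial_z$ is a derivation that sends $X_y$ to $1\otimes1$ if $y=z$ and to $0$ otherwise. It therefore maps polynomials in $X$ to tensors of polynomials in $X$. By continuity, $\partial_{j,z}F\in\PP^{m+1}_{r'}$.

When $F$ is a tensor of polynomials, the Leibniz rule gives
\[
[S,S']_{j,l}=\sum_z(\partial_{j,z}F)^\circ\mathbin\#D_z^lS'.
\]
Here $\#$ puts the $l$-th factor of the second tensor between the two split factors of the first, and multiplies the three. The identity extends to all $F$ by continuity. The $z$-th term has $\|\cdot\|_{r'}$-norm at most $a_{j,z}\|D_z^lS'\|_{r'}$.
\end{proof}

\subsection{Real-time evolution}

\begin{definition}
A self-adjoint $U\in\A$ is \emph{$(J,r)$-regular} if every $\delta_U\sigma_z$ has a lift $P_z\in\PP^1_r$ with $c_0(P_z)\le J$ and $|P_z|_r-c_0(P_z)\le Jr$.
\end{definition}

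By convexity, the same lifts show that $U$ is $(J,s)$-regular for all $s\le r$.

\begin{lemma}\label{lem:dyn}
Let $U$ be $(J,r)$-regular, $|t_1|,\dots,|t_n|\le T$, and $r'<re^{-JT}$. Then
\[
\|(\alpha^U_{t_1}\otimes\dots\otimes\alpha^U_{t_n})S\|_{r'}\le\|S\|_r.
\]
If $\|S\|_r<\infty$, the tensor on the left depends continuously on the $t_j$ in $\|\cdot\|_{r'}$.
\end{lemma}

\begin{proof}
Write $\alpha$ for $\alpha^U$. Let $y\in\ell^\infty(I;\PP^1_{r'})$ satisfy $s:=\sup_z|y_z-\alpha_t\sigma_z|_{r'}<r$ for some $t$. The substitution $a\mapsto\alpha_ta$, $\xi_z\mapsto y_z-\alpha_t\sigma_z$ is a contractive homomorphism $\FF_r\to\FF_{r'}$ that sends $X_z$ to $y_z$. Its restriction $P\mapsto P(y)$ to $\PP_r^1$ is thus independent of $t$ and takes values in $\PP^1_{r'}$. Moreover,
\begin{equation}\label{eq:gron}
|P_z(y)-\alpha_t\delta_U\sigma_z|_{r'}\le|P_z|_s-c_0(P_z)\le Js.
\end{equation}
The vector field $y\mapsto(P_z(y))_z$ is bounded on the open set of such $y$. It is locally Lipschitz there, because $\sum_mmc_m(P_z)s^{m-1}\le2J/(r-s)$.

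Solve $\dot y_z=P_z(y)$ with $y_z(0)=X_z$. By \eqref{eq:gron} and Gronwall's inequality,
\[
\sup_z|y_z(t)-\alpha_t\sigma_z|_{r'}\le r'e^{J|t|},
\]
so the solution exists for $|t|\le T$. The same estimate for the terms of degree zero, which start at distance $0$, gives $y_z(t)^\circ=\alpha_t\sigma_z$.

Finally, substitute $y(t_j)$ in the $j$-th factor of a lift $F$ of $S$. The result is a lift of $(\alpha_{t_1}\otimes\dots\otimes\alpha_{t_n})S$ of norm at most $|F|_r$. It is continuous in the $t_j$ for polynomial $F$, and hence for all $F$.
\end{proof}

\section{Renormalization map and its fixed points}\label{s:ren}

\subsection{Norms on insertions}
Fix $\gamma>0$, and add to $I$ an index $0$ with $D_0^l=\gamma\cdot\mathrm{id}$. For a stationary insertion $\Psi$ without component of order zero, and for $\nu\ge8$, put
\begin{equation}\label{eq:norm}
\|\Psi\|_{r,\nu}=\sup_{z\in I\cup\{0\}}\ \sum_{n\ge1}\nu^n\sum_{l=1}^n\int_{\mathbb T^n}\|D_z^l\Psi_n(\tau)\|_r\,d\tau.
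\end{equation}
The terms with $z\in I$ measure the size of $\Psi$ per site. The term with $z=0$ makes the norm complete and gives $|\Psi|\le\|\Psi\|_{r,\nu}/\gamma$. No constant below depends on $\gamma$, which is why the estimates are uniform in the volume.

Let $\Xi$ be stationary. For an insertion $\Theta$, define $\{\Xi,\Theta\}$ as the sum over $m$, $n$ and $l\le n$ of the insertions
\[
(s_1,\dots,s_n,\tau_2,\dots,\tau_m)\longmapsto\big[\Theta_n(s),\,\Xi_m(s_l,\tau_2,\dots,\tau_m)\big]_{l,1},
\]
where the commutator is placed at time $s_l$. By stationarity of $\Xi$, this is well defined when $\sum_nn|\Theta_n|<\infty$, and $|\{\Xi,\Theta\}|\le2|\Xi|\sum_nn|\Theta_n|$. Up to relabelling of legs, $\{\Xi,\cdot\}$ is a derivation. It preserves stationarity, and
\begin{equation}\label{eq:theta}
\theta\{\Xi,\Theta\}=-\{\theta\Xi,\theta\Theta\}.
\end{equation}

\begin{lemma}\label{lem:bracket}
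For stationary $\Xi,\Psi$ and $r'<r$,
\[
\|\{\Xi,\Psi\}\|_{r',\nu}\le\frac4{r-r'}\|\Xi\|_{r,\nu}\|\Psi\|_{r,\nu}.
\]
\end{lemma}

\begin{proof}
Fix $z$. By the Jacobi identity, and trivially if $z=0$,
\[
\sum_j\|D_z^j[\Psi_n,\Xi_m]_{l,1}\|_{r'}\le\sum_{j\le n}\|[D^j_z\Psi_n,\Xi_m]_{l,1}\|_{r'}+\sum_{j\le m}\|[\Psi_n,D_z^j\Xi_m]_{l,1}\|_{r'}.
\]
In the first sum, fix $n,j,s$ and apply Lemma~\ref{lem:comm} to $S=D_z^j\Psi_n(s)$. Sum over $l$, and over $m$ with weight $\nu^m$, and integrate over $\tau_2,\dots,\tau_m$. Since $\Xi$ is stationary, the result is at most $2\|S\|_r\|\Xi\|_{r,\nu}/(r-r')$. The remaining sum and integral over $n,j,s$, with weight $\nu^n$, turn $\|S\|_r$ into at most $\|\Psi\|_{r,\nu}$.

In the second sum, use $s$ and the differences $\tau_i-s_l$ as variables. Then $S=D_z^j\Xi_m$ depends on neither $s$ nor $l$, and the same argument applies with $\Xi$ and $\Psi$ interchanged.
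\end{proof}

\subsection{The linearized problem}
The next proposition splits an insertion into an instantaneous part, a small remainder, and a part that acts only through commutators with other insertions.

\begin{prop}\label{prop:hom}
Let $U$ be $(J,r)$-regular with $J\ge1$. Let $\nu>\nu'\ge8$ and $T\ge1$, let $b\ge1$ be an integer, and put $r'=re^{-2JbT}/4$. Suppose that $\Psi$ is real and stationary, with $\|\Psi\|_{r,\nu}\le\varepsilon$.

Then there are $Q=Q^*\in\A$ and stationary insertions $R,\Xi$, with $\theta R=R$ and $\theta\Xi=-\Xi$, such that
\begin{equation}\label{eq:hom}
\av{(\Psi-\bar Q-R)\,\Theta}_U=\av{\{\Xi,\Theta\}}_U
\end{equation}
whenever $\sum_nn|\Theta_n|<\infty$. Moreover,
\[
\|\bar Q\|_{r',\nu'}+\|\Xi\|_{r',\nu'}\le\frac{C\varepsilon}{r'},\qquad
\|R\|_{r',\nu'}\le\frac{C\varepsilon}{r'}\Big(e^{-e^T/4}+(\nu'/\nu)^{2^b}\Big).
\]
\end{prop}

\begin{proof}
Write $\alpha$ for $\alpha^U$. Components of order $n>2^b$ are put into $R$, where they contribute at most $(\nu'/\nu)^{2^b}\varepsilon$. The component of order one is constant and is put into $\bar Q$. For $2\le n\le2^b$ we merge the legs of $\Psi_n$ one at a time. By linearity, it suffices to describe this for elementary tensors at fixed distinct times. Denote the legs of $\Theta$ by $B_l(s_l)$.

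\smallskip
\emph{Step 1: moving one leg.}
Let $A(\tau)$ be a leg of $\Psi_n$. Let $\tau_-<\tau<\tau_+$ be the times, lifted to $\mathbb R$, of its cyclic neighbours among the legs of $\Psi_n$. The neighbours coincide if there are only two legs. Put $\ell=\min(\tau-\tau_-,\tau_+-\tau)$. Set $v=2\ell$ if $\ell=\tau-\tau_-$, and $v=-2\ell$ otherwise. On the rectangle
\[
\Pi=\{w=u+it:\ \tau_--\tau\le u\le\tau_+-\tau,\ |t|\le T\}
\]
consider the kernel
\[
K(w)=\frac{v\,e^{1-\cos w}}{w\,(v+w)}.
\]
Its only pole in $\Pi$ is at $0$, with residue $1$.

On $\Pi$ we have $|u|\le1$, so $|e^{1-\cos w}|\le e^{1-\frac12\cosh t}<2$. We also have $|v+w|^2\ge\ell^2+t^2$ on $\Pi$, and $|w|^2\ge\ell^2+t^2$ on its vertical sides. Hence the integral of $|K|/2\pi$ is at most
\begin{equation}\label{eq:mass}
\begin{cases}
4&\text{over the two vertical sides,}\\
2e^{-e^T/4}&\text{over the two horizontal sides,}\\
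C&\text{over $\Pi$, with respect to area.}
\end{cases}
\end{equation}
These bounds do not depend on $\ell$.

Let $f(u+it)$ be the bracket $\av\cdot_U$ of all the legs of $\Psi_n$ and $\Theta$, with $A(\tau)$ replaced by $(\alpha_{-t}A)(\tau+u)$. By Lemma~\ref{lem:pert}, $f$ is holomorphic inside $\Pi$ except on the lines $u=s_l-\tau$. Its jump $j_l(t)$ across such a line is the bracket in which the moving leg is deleted and $B_l$ is replaced by $[B_l,\alpha_{-t}A]$. Cauchy's formula on the rectangles between these lines gives
\begin{equation}\label{eq:cauchy}
f(0)=\frac1{2\pi i}\oint_{\partial\Pi}fK\,dw-\frac1{2\pi}\sum_{l:\,\tau_-<s_l<\tau_+}\int_{-T}^TK(s_l-\tau+it)\,j_l(t)\,dt.
\end{equation}

The horizontal sides are put into $R$. The sum over $l$ has the form $\av{\{\Xi,\Theta\}}_U$. In this contribution to $\Xi$, the first leg at time $s\in(\tau_-,\tau_+)$ carries
\[
-\frac1{2\pi}\int_{-T}^TK(s-\tau+it)\,\alpha_{-t}A\,dt,
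\]
and the other legs are the remaining legs of $\Psi_n$. On the vertical sides, by (P2), $\alpha_{-t}A$ merges with a neighbour. These terms have one leg fewer, and we continue with them.

\smallskip
\emph{Step 2: the order of the moves.}
Number the legs $0,\dots,n-1$ in cyclic order, starting from the first tensor factor. A merged leg keeps the number and the time of the leg that did not move. In round $i=1,\dots,b$, move the legs whose numbers are odd multiples of $2^{i-1}$.

The neighbours of these legs have numbers divisible by $2^i$, so they do not move in that round. Each original operator is therefore evolved at most once per round. After the last round only leg $0$ is left, and this term is put into $\bar Q$.

Now integrate over the times of the legs that were moved. The construction depends only on time differences and not on $\Theta$. It thus produces stationary insertions satisfying \eqref{eq:hom}. In particular, the final term of order one is constant.

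\smallskip
\emph{Step 3: the norms.}
Fix $\tau\in\mathbb T^n$. Every term produced is a superposition of tensors $S$ obtained from $(\alpha_{t_1}\otimes\dots\otimes\alpha_{t_n})\Psi_n(\tau)$, with $|t_l|\le bT$, by permuting and multiplying factors. We have
\[
[\sigma_z,\alpha_tA]=\alpha_t[\alpha_{-t}\sigma_z,A],\qquad
\alpha_{-t}\sigma_z=\sigma_z-\int_0^t\alpha_{-s}\delta_U\sigma_z\,ds.
\]
Put $\rho=re^{-JbT}/3$, so that $r'<\rho e^{-JbT}$. The Leibniz rule and Lemma~\ref{lem:dyn} give $\sum_j\|D_z^jS\|_{r'}\le m_{z,n}(\tau)$, where
\[
m_{z,n}(\tau)=\sum_{l=1}^n\Big(\|D_z^l\Psi_n(\tau)\|_\rho+\int_{-bT}^{bT}\big\|[\alpha_s\delta_U\sigma_z,\Psi_n(\tau)]_{1,l}\big\|_\rho\,ds\Big).
\]
The integral is omitted for $z=0$. This bound does not depend on the $t_l$.

By Lemma~\ref{lem:dyn}, $\|\alpha_s\delta_U\sigma_z\|_{2\rho}\le2J$. Applying Lemma~\ref{lem:comm} for each fixed $s$, we obtain
\begin{equation}\label{eq:m}
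\sum_n\nu^n\int m_{z,n}(\tau)\,d\tau\le\Big(1+\frac{8JbT}\rho\Big)\varepsilon\le\frac{7\varepsilon}{r'}.
\end{equation}

By \eqref{eq:mass}, the superposition that is left with $n'$ legs has total mass at most $4^{n-n'}$. The next move contributes terms of order $n'$ to $R$ and to $\Xi$, with this mass multiplied by at most $2e^{-e^T/4}$ and $C$ respectively. The term put into $\bar Q$ has order one and mass at most $4^{n-1}$. Since $\nu'\ge8$,
\[
\sum_{n'\le n}4^{n-n'}(\nu')^{n'}\le2\nu^n.
\]
Together with \eqref{eq:m}, this proves the stated bounds.

\smallskip
\emph{Step 4: reality.}
Apply \eqref{eq:hom} to $\theta\Theta$ and take complex conjugates. By (P1) and \eqref{eq:theta}, the triple $(Q^*,\theta R,-\theta\Xi)$ also satisfies \eqref{eq:hom}. Since $\theta$ preserves the norms, the average of the two triples has all the required properties.
\end{proof}

\subsection{The renormalization step}

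\begin{prop}\label{prop:step}
There is an absolute constant $C_1\ge1$ with the following property. In the setting of Proposition~\ref{prop:hom}, put $r_+=r'/2$ and assume $C_1\varepsilon\le r_+^2$. Then there are $Q=Q^*\in\A$ and a real stationary $\Psi_+$ such that
\[
\av{e^\Psi}_U=\av{e^{\Psi_+}}_{U+Q},
\]
and
\[
\|\bar Q\|_{r_+,\nu'}\le\frac{C_1\varepsilon}{r_+},\qquad
\|\Psi_+\|_{r_+,\nu'}\le\frac{C_1\varepsilon}{r_+^3}\Big(e^{-e^T/4}+(\nu'/\nu)^{2^b}+\varepsilon\Big).
\]
\end{prop}

\begin{proof}
Take $Q,R,\Xi$ from Proposition~\ref{prop:hom}. Put $\Upsilon=\Psi-\bar Q-R$ and $\mathcal L=\{\Xi,\cdot\}$. Applying Lemma~\ref{lem:bracket} $m$ times, with a loss of $r_+/m$ in the radius each time, gives
\[
\frac1{m!}\|\mathcal L^m\Phi\|_{r_+,\nu'}\le\vartheta^m\|\Phi\|_{r',\nu'},\qquad\vartheta:=\frac{4e\|\Xi\|_{r',\nu'}}{r_+}\le\frac{C\varepsilon}{r_+^2}.
\]
For large $C_1$ we have $\vartheta\le1/2$. The series
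\[
\Psi(s)=\sum_{m\ge0}\Big(\frac{s^m}{m!}\mathcal L^m\Psi-\frac{s^{m+1}}{(m+1)!}\mathcal L^m\Upsilon\Big)
\]
then converges for $|s|<2$. It solves $\dot\Psi(s)=\mathcal L\Psi(s)-\Upsilon$ with $\Psi(0)=\Psi$. For real $s$ it is stationary, and it is real by \eqref{eq:theta}. Since $\mathcal L$ is a derivation up to relabelling, \eqref{eq:hom} gives
\[
\frac d{ds}\av{e^{\Psi(s)}}_U=\av{\{\Xi,e^{\Psi(s)}\}}_U-\av{\Upsilon e^{\Psi(s)}}_U=0.
\]

Put $\Psi_+=\Psi(1)-\bar Q$. Then $\av{e^\Psi}_U=\av{e^{\Psi_+}}_{U+Q}$. The difference $\Psi_+-R$ consists of the terms with $m\ge1$, so its norm is at most
\[
2\vartheta\big(\|\Psi\|_{r',\nu'}+\|\Upsilon\|_{r',\nu'}\big)\le C\varepsilon^2/r_+^3.\qedhere
\]
\end{proof}

\subsection{Convergence to a fixed point}
The map $(U,\Psi)\mapsto(U+Q,\Psi_+)$ fixes every pair $(U,0)$. We now show that nearby orbits converge to such a pair.

\begin{theorem}\label{thm:pos}
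There is an absolute constant $C_2$ with the following property. Let $U$ be $(J,1)$-regular with $J\ge2$. Let $\Psi$ be real and stationary, with $\Psi_0=0$ and $\sum_nn16^n\int\|\Psi_n\|_1<\infty$. Suppose that
\[
\sup_{z\in I}\sum_n16^n\sum_l\int\|D_z^l\Psi_n\|_1\le e^{-L},\qquad L=C_2J\log^2J.
\]
Then $\av{e^\Psi}_U=\av{e^{\bar U_\infty}}$ for some self-adjoint $U_\infty\in\A$. In particular, $\av{e^\Psi}_U>0$.
\end{theorem}

\begin{proof}
Choose $\gamma$ so small that $\|\Psi\|_{1,16}\le e^{-L}$. For $j\ge0$ set
\[
L_j=(3/2)^jL,\qquad\nu_j=8(1+2^{-j}),\qquad T_j=\log(4L_j).
\]
Let $b_j$ be the least integer with $2^{b_j}\ge2^{j+2}L_j$. Put $r_0=1$ and $r_{j+1}=r_je^{-4Jb_jT_j}/8$. Since $\nu_{j+1}/\nu_j\le1-2^{-j-2}$, both $e^{-e^{T_j}/4}$ and $(\nu_{j+1}/\nu_j)^{2^{b_j}}$ are at most $e^{-L_j}$.

We have $b_j,T_j\le C(j+1)\log L$. Hence
\[
\log(1/r_{j+1})\le CJ(j+1)^3\log^2L\le CJ(3/2)^j\log^2L.
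\]
The ratio $J\log^2L/L$ tends to $0$ as $C_2\to\infty$, uniformly in $J\ge2$. So for large $C_2$,
\begin{equation}\label{eq:small}
3C_1r_{j+1}^{-3}\le e^{L_j/2}\ \text{ for all }j,\qquad\sum_je^{-L_j/2}\le1.
\end{equation}

Starting from $(U,\Psi)$, we construct pairs $(U_j,\Psi^{(j)})$ such that
\begin{itemize}
\item $U_j$ is $(J+\sum_{i<j}e^{-L_i/2},\,r_j)$-regular;
\item $\Psi^{(j)}$ is real and stationary, with $\|\Psi^{(j)}\|_{r_j,\nu_j}\le e^{-L_j}$;
\item $\av{e^{\Psi^{(j)}}}_{U_j}=\av{e^\Psi}_U$.
\end{itemize}
Given the $j$-th pair, apply Proposition~\ref{prop:step} with $2J$ in place of $J$ and with $\varepsilon=e^{-L_j}$. Its hypothesis holds by \eqref{eq:small}. We obtain $U_{j+1}=U_j+Q_j$ and an insertion $\Psi^{(j+1)}$ of norm at most $3C_1r_{j+1}^{-3}e^{-2L_j}\le e^{-L_{j+1}}$.

Also, $\|\bar Q_j\|_{r_{j+1},\nu_{j+1}}\le r_{j+1}e^{-L_j/2}$. So each $[\sigma_z,Q_j]$ has a lift in $\PP^1_{r_{j+1}}$ of norm at most $r_{j+1}e^{-L_j/2}$. This gives the required regularity of $U_{j+1}$.

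Finally, $\|Q_j\|\le e^{-L_j/2}/\gamma$ and $|\Psi^{(j)}|\le e^{-L_j}/\gamma$. Hence $U_j$ converges in norm to a self-adjoint $U_\infty$, and $\av{e^\Psi}_U=\av{e^{\bar U_\infty}}$. This number is positive by \eqref{eq:araki}.
\end{proof}

\section{Random clusters and decay of correlation}\label{s:decay}

\subsection{The random-cluster measure}
Put $Y_e=e^{\beta\bar h_e}$, and $Y_F=\prod_{e\in F}Y_e$ for finite $F\subset\EE$. Inserting $Y_F$ removes the bonds of $F$ from the Hamiltonian. The norm
\[
\tn f=\sum_{n\ge0}32^n\int\|f_n\|_1
\]
is submultiplicative on insertions. We say that $f$ is \emph{supported on} $X$ if all its legs lie in $\A(X)$.

\begin{corollary}\label{cor:prod}
Put $J=2+2\beta\Delta(2d^2)^k$ and $\varepsilon_*=\frac18e^{-C_2J\log^2J}$. Let $(f_i)$ be a finite family of real stationary insertions, supported on non-empty finite sets $X_i$, with
\[
\sum_{i:\,x\in X_i}\tn{f_i}\le\varepsilon_*\quad\text{for every }x\in V.
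\]
Then $\av{Y_F\prod_i(1+f_i)}>0$ for every finite $F\subset\EE$.
\end{corollary}

\begin{proof}
For $U=\beta H_F$ we have $\delta_U\sigma_z=i\beta\sum_{e\notin F}[h_e,\sigma_z]$. So $U$ is $(J,1)$-regular by \eqref{eq:local}. Write $\sum_i\log(1+f_i)=a+\Psi$, where $a\in\mathbb R$ is the component of order zero.

We have $\tn{\log(1+f_i)}\le2\tn{f_i}$, $\|D_z^lS\|_1\le4\|S\|_1$ and $n16^n\le32^n$. Moreover, $D_z^l$ annihilates the $i$-th term unless the site of $\sigma_z$ lies in $X_i$. Thus Theorem~\ref{thm:pos} applies, and the bracket equals $e^a\av{e^\Psi}_U>0$.
\end{proof}

By \eqref{eq:local}, $\tn{Y_e^{\pm1}}\le\exp(32\beta(2d^2)^k)$. We fix the constant $c$ in Theorem~\ref{thm:rc} so large that
\begin{equation}\label{eq:q}
q\,\tn{Y_e^{\pm1}}\le\varepsilon_*/(4\Delta)\quad\text{for all }\beta>0\text{ and }e\in\EE.
\end{equation}
For finite $B\subset\EE$ and $\eta\subset B$, define
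\[
\Theta_B(\eta)=\prod_{e\in\eta}(1-qY_e)\prod_{e\in B\setminus\eta}qY_e,\qquad\mu_B(\eta)=\av{\Theta_B(\eta)}.
\]
The bonds in $\eta$ are called \emph{open}, and those in $B\setminus\eta$ \emph{closed}. Note that $\sum_\eta\Theta_B(\eta)=1$.

\begin{prop}\label{prop:measure}
For every KMS state, the $\mu_B$ are consistent, strictly positive probability measures. Moreover:
\begin{enumerate}
\item given the states of any finite set of other bonds, a bond is closed with probability at least $q^2$;
\item for $A\in\A(X)$ we have $|\av{\bar A\,\Theta_B(\eta)}|\le K_X\|A\|\mu_B(\eta)$, where $K_X=128(2d^2)^{|X|}/\varepsilon_*$.
\end{enumerate}
\end{prop}

\begin{proof}
Consistency is immediate, and positivity follows from Corollary~\ref{cor:prod} and \eqref{eq:q}. For $e\notin B$, the same corollary gives
\[
\av{qY_e\Theta_B(\eta)}-q^2\av{\Theta_B(\eta)}=q\av{Y_e(1-qY_e^{-1})\Theta_B(\eta)}>0,
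\]
which proves (i).

If $A=A^*$ and $\|A\|\le2/K_X$, then $\tn{\bar A}\le\varepsilon_*/2$. Hence $\av{(1\pm\bar A)\Theta_B(\eta)}>0$. Splitting a general $A$ into real and imaginary parts gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rc}(i)]
Consider the finite system with bond set $\eta$. By \eqref{eq:duhamel}, $W(\eta)=\mu_\eta(\eta)\tr e^{-\beta H_\eta}$, which is positive.
\end{proof}

\subsection{Factorization across closed bonds}
For finite $\Gamma\subset V$, let $\partial\Gamma$ be the set of bonds meeting both $\Gamma$ and its complement. Let $\av\cdot^\Gamma$ be the bracket of the Gibbs state on $\Gamma$ with the bonds $e\subset\Gamma$. It does not depend on $\varphi$.

\begin{lemma}\label{lem:factor}
If $\Theta$ is supported on $\Gamma$ and $\Theta'$ on $V\setminus\Gamma$, then
\[
\av{\Theta\,\Theta'\,Y_{\partial\Gamma}}=\av\Theta^\Gamma\av{\Theta'\,Y_{\partial\Gamma}}.
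\]
The same identity holds for legs at fixed times.
\end{lemma}

\begin{proof}
It suffices to treat legs at fixed distinct non-zero times. Put $U=\beta H_{\partial\Gamma}$ and $H=\beta\sum_{e\subset\Gamma}h_e$. On $\A(\Gamma)$ we have $\delta_U=i[H,\cdot\,]$. By \eqref{eq:SD}, for $A\in\A(\Gamma)$ the function
\[
u\mapsto\av{(e^{uH}Ae^{-uH})(u)\cdots}_U
\]
is locally constant. It does not jump at the legs of $\Theta'$, because these commute with $\A(\Gamma)$.

We can therefore slide the legs $A_1(\tau_1),\dots,A_n(\tau_n)$ of $\Theta$, listed in time order, back to time $0$. This gives
\[
\av{\Theta\Theta'}_U=\lambda\Big(\prod_{j=1}^ne^{-\tau_jH}A_je^{\tau_jH}\Big),\qquad\text{where }\lambda(A):=\av{A(0)\Theta'}_U.
\]
Sliding a leg once around the circle shows that $\lambda(AA')=\lambda(e^HA'e^{-H}A)$ on the matrix algebra $\A(\Gamma)$. This forces $\lambda(A)=\lambda(1)\tr(e^{-H}A)/\tr e^{-H}$, and the lemma follows.
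\end{proof}

\subsection{Uniqueness and clustering}

\begin{proof}[Proof of Theorem~\ref{thm:rc}(ii)]
Let $\varphi,\varphi'$ be KMS states, with brackets $\av\cdot,\av\cdot'$ and measures $\mu_B,\mu'_B$. Let $A\in\A(X)$, let $\Lambda\supset X$ be finite, and let $B$ be the set of bonds meeting $\Lambda$. Writing $\Theta$ for $\Theta_B$, we have
\begin{equation}\label{eq:two}
\varphi(A)-\varphi'(A)=\sum_{\eta,\eta'\subset B}\Big(\av{\bar A\Theta(\eta)}\av{\Theta(\eta')}'-\av{\Theta(\eta)}\av{\bar A\Theta(\eta')}'\Big).
\end{equation}

Let $\Gamma\supset X$ be the set of sites connected to $X$ by $\eta\cup\eta'$. Suppose that $\Gamma\subset\Lambda$. Then all bonds of $\partial\Gamma$ belong to $B$ and are closed in both configurations. Let $\Theta^{\rm in}$ be the product of those factors of $\Theta$ whose bonds lie in $\Gamma$. By Lemma~\ref{lem:factor}, the summand in \eqref{eq:two} equals
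\begin{equation}\label{eq:anti}
\av{\bar A\Theta^{\rm in}(\eta)}^\Gamma\av{\Theta^{\rm in}(\eta')}^\Gamma-\av{\Theta^{\rm in}(\eta)}^\Gamma\av{\bar A\Theta^{\rm in}(\eta')}^\Gamma
\end{equation}
times a factor that does not depend on the configurations inside $\Gamma$. Exchanging $\eta$ and $\eta'$ inside $\Gamma$ preserves $\Gamma$ and changes the sign of \eqref{eq:anti}. So the terms with $\Gamma\subset\Lambda$ cancel.

Reveal the bonds one at a time under $\mu_B\otimes\mu_B'$. By Proposition~\ref{prop:measure}(i), each is closed in both configurations with conditional probability at least $q^4$. Thus $\eta\cup\eta'$ is stochastically dominated by $\Prob_p$. By Proposition~\ref{prop:measure}(ii),
\[
|\varphi(A)-\varphi'(A)|\le2K_X\|A\|\,\Prob_p(X\leftrightarrow V\setminus\Lambda).
\]
Letting $\Lambda$ increase to $V$ proves uniqueness.

For the covariance, write $\varphi(AA')-\varphi(A)\varphi(A')$ as
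\[
\sum_{\eta,\eta'\subset B}\Big(\av{\overline{AA'}\,\Theta(\eta)}\av{\Theta(\eta')}-\av{\overline{A'}\,\Theta(\eta)}\av{\bar A\Theta(\eta')}\Big).
\]
Suppose that $\Gamma\subset\Lambda\setminus X'$. By (P2) and Lemma~\ref{lem:factor}, the leg $(AA')(\tau)$ splits into $A(\tau)$ inside and $A'(\tau)$ outside. Both resulting factors are independent of $\tau$ by stationarity. The summand is again \eqref{eq:anti} times an outside factor, so these terms cancel. The remaining terms contribute at most
\[
(K_{X\cup X'}+K_XK_{X'})\|A\|\|A'\|\,\Prob_p\big(X\leftrightarrow X'\cup(V\setminus\Lambda)\big).
\]
Letting $\Lambda$ increase to $V$ completes the proof.
\end{proof}

To pass from bonds to the edges of a graph, we use a standard comparison.

\begin{lemma}\label{lem:compare}
Let $G$ have bounded degree, and let the bonds have bounded diameter in $G$. For each $p<1$ there are $p'<1$ and a coupling in which every $\Prob_p$-cluster of bonds is contained in a cluster of edge percolation on $G$ with parameter $p'$.
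\end{lemma}

\begin{proof}
For each bond $e$, choose a set $E_e$ of edges consisting of geodesics from one site of $e$ to the others. For some $N\ge1$, every $E_e$ has at most $N$ edges and every edge lies in at most $N$ of these sets.

Mark the pairs $(e,f)$ with $f\in E_e$ independently with probability $p^{1/N}$. Open a bond if all its pairs are marked, and open an edge if one of its pairs is marked. The bonds are then independent and open with probability at least $p$. The edges are independent and open with probability at most $p'=1-(1-p^{1/N})^N$. The sites of every open bond are joined by open edges.
\end{proof}

We also need two standard facts about the Ising model $h_{\{x,y\}}=-s_xs_y$, where $s_x=\operatorname{diag}(1,-1)$. Its random-cluster measures dominate edge percolation with parameter $\tanh\beta$; see \cite[Chapters~1 and~3]{Gri}. It follows that:
\begin{enumerate}[label={\normalfont(I\arabic*)}]
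\item on a finite graph, the expectation of $s_xs_y$ is at least $\Prob_{\tanh\beta}(x\leftrightarrow y)$;
\item if percolation with parameter $\tanh\beta$ has an infinite cluster, then the limits with plus and minus boundary conditions are distinct KMS states.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
If $p_c(G)=1$, then Lemma~\ref{lem:compare} shows that all bond clusters are almost surely finite for every $p<1$. So Theorem~\ref{thm:rc}(ii) applies at every $\beta$. If $p_c(G)<1$, then (I2) gives two KMS states for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dilute}]
Single-site bonds do not affect connectivity. Choose $p<1$ with $1-p=e^{-L}/p_c$, which is possible for large $L$. Then $(p_c+e^{-L})p<p_c$. By Fubini's theorem, for almost every retained graph, percolation on it with parameter $p$ has no infinite cluster. Theorem~\ref{thm:rc}(ii) therefore applies whenever $q^4\ge e^{-L}/p_c$. For large $L$, this holds when $\beta$ is at most a small constant times $L/\log^2L$.
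\end{proof}

\section{Absence of zeros}\label{s:zeros}

For $g=(g_e)$ with $g_e\in\A(e)$, let $Z_g(B)$ be the trace in \eqref{eq:zerofree}, and put
\[
W_g(\eta)=\sum_{F\subset\eta}(-q)^{|\eta\setminus F|}Z_g(F).
\]
Thus $W_0=W$. As before, $W_g$ is multiplicative over components, and
\begin{equation}\label{eq:expand}
Z_g(B)=\sum_{\eta\subset B}q^{|B\setminus\eta|}W_g(\eta).
\end{equation}
We first show that the complex weights are controlled by the positive ones.

\begin{lemma}\label{lem:complex}
For every $\rho>0$ there is $\zeta=\zeta(d,k,\Delta,\beta,\rho)>0$ such that, if all $\|g_e\|\le\zeta$, then for all finite $\eta\subset\EE$,
\[
|W_g(\eta)/W(\eta)-1|\le(1+2\rho)^{|\eta|}-1.
\]
\end{lemma}

\begin{proof}
Work in the finite system with bond set $\eta$. Write $e^{-\bar g_e}=1+f_e^0+if_e^1$, with $f_e^0,f_e^1$ real and stationary. For small $\zeta$, both have $\tn\cdot$-norm at most $\rho\varepsilon_*/(4\Delta)$. By \eqref{eq:duhamel},
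\begin{equation}\label{eq:Wg}
W_g(\eta)=Z_0(\eta)\Big\langle\prod_{e\in\eta}\big(1-qY_e+f_e^0+if_e^1\big)\Big\rangle.
\end{equation}

Fix $F\subset\eta$, and choose $f_e\in\{f_e^0,f_e^1\}$ for each $e\in F$. By Corollary~\ref{cor:prod},
\[
P(s):=Z_0(\eta)\Big\langle\prod_{e\in F}(1-qY_e+s_ef_e/\rho)\prod_{e\in\eta\setminus F}(1-qY_e)\Big\rangle
\]
is positive for all $s\in\{\pm1\}^F$. The average of $P(s)$ is $W(\eta)$, so the average of $P(s)\prod_{e\in F}s_e$ has modulus at most $W(\eta)$. That is,
\[
Z_0(\eta)\Big|\Big\langle\prod_{e\in F}f_e\prod_{e\in\eta\setminus F}(1-qY_e)\Big\rangle\Big|\le\rho^{|F|}W(\eta).
\]
Expanding \eqref{eq:Wg} and summing over non-empty $F$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rc}(iii)]
For a bond $e$, let $N_e$ be the number of sites connected to a site of $e$ under $\Prob_p$. By H\"older's inequality, $\sup_e\E_p\exp(aN_e/k)<\infty$. Choose $\kappa\in(0,1)$ with $(1-\kappa)^{-\Delta}\le\exp(a/2k)$. Then choose $\rho>0$ so small that
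\begin{equation}\label{eq:rho}
2\,\E_p\big[\big((1+2\rho)^{\Delta N_e}-1\big)(1-\kappa)^{-\Delta N_e}\big]\le\kappa\quad\text{for all }e\in\EE.
\end{equation}
Take $\zeta$ from Lemma~\ref{lem:complex}, and put $R(B)=Z_g(B)/Z_0(B)$. We prove by induction on $|B|$ that
\begin{equation}\label{eq:ind}
|R(B)-R(B')|\le\kappa|R(B')|\qquad\text{whenever }B'=B\setminus\{e\},\ e\in B.
\end{equation}
Since $R(\emptyset)=1$, this implies that $R(B)\neq0$ for all $B$.

Sample $\eta\subset B$ and $\eta'\subset B'$ independently, with probabilities proportional to the terms of \eqref{eq:expand} for $Z_0(B)$ and $Z_0(B')$. By \eqref{eq:duhamel}, these laws are the random-cluster measures of the finite systems with bond sets $B$ and $B'$.

Let $\Gamma\supset e$ be the set of sites connected to a site of $e$ by $\eta\cup\eta'$. It does not depend on the state of $e$. As in Section~\ref{s:decay}, $|\Gamma|$ is stochastically dominated by $N_e$. Let $\iota,\iota'$ be the parts of $\eta,\eta'$ inside $\Gamma$, and let $B_\Gamma\subset B'$ be the set of bonds of $B$ disjoint from $\Gamma$.

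Expand $Z_g(B)Z_0(B')$ and $Z_0(B)Z_g(B')$ by \eqref{eq:expand}. Once $\Gamma,\iota,\iota'$ are fixed, both configurations are unrestricted on $B_\Gamma$. In either product, summing over them gives $Z_g(B_\Gamma)Z_0(B_\Gamma)=R(B_\Gamma)Z_0(B_\Gamma)^2$. Hence
\[
R(B)=\E\Big[R(B_\Gamma)\frac{W_g(\iota)}{W(\iota)}\Big],\qquad
R(B')=\E\Big[R(B_\Gamma)\frac{W_g(\iota')}{W(\iota')}\Big].
\]
At most $\Delta|\Gamma|$ bonds meet $\Gamma$, so the induction hypothesis gives
\[
|R(B_\Gamma)|\le(1-\kappa)^{-\Delta|\Gamma|}|R(B')|.
\]
Subtracting the two expectations, and using Lemma~\ref{lem:complex} and \eqref{eq:rho}, we obtain \eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Assume (i). The tree-graph inequalities of Aizenman and Newman \cite{ANe}, which hold on every graph, give
\[
\E_{p'}|\mathcal C_x|^n\le(2n-3)!!\,\chi(p')^{2n-1}.
\]
So edge clusters have a uniform exponential moment for every $p'<1$. By Lemma~\ref{lem:compare}, the same holds for bond clusters at every $p<1$. Now Theorem~\ref{thm:rc}(iii) gives (ii).

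Conversely, assume (ii). Apply it to the Ising model, with additional bonds $\{x\}$ carrying $h_{\{x\}}=0$. Fix a finite subgraph and a vertex $x$ in it. Put a complex field $w$ at $x$ and a complex field $z$ at all other vertices. For $|w|,|z|\le\zeta$, the partition function is non-zero and has the form
\[
Z(w,z)=Z(0,z)\big(\cosh w+m(z)\sinh w\big),
\]
with $m$ holomorphic. The values of $\tanh w$ cover a neighbourhood of $0$, so $|m(z)|$ is bounded by a constant depending only on $\zeta$. By Cauchy's estimate, so is $m'(0)$.

But $m'(0)$ is the sum over $y\ne x$ of the expectations of $s_xs_y$. Using (I1) and exhausting $G$, we get $\chi(\tanh\beta)<\infty$. Since $\beta$ is arbitrary, (i) follows.
\end{proof}

\begin{example}\label{ex}
On a tree, $\E_p|\mathcal C_x|=\sum_yp^{\operatorname{dist}(x,y)}$. So condition (i) of Theorem~\ref{thm:zeros} holds if balls grow subexponentially, uniformly in their centres. The comb is one such tree.

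The condition also holds on the Sierpi\'nski gasket graph. We check it by first obtaining decay from bounded cutsets and then improving it by a quadratic recursion. Hlushchanka and Peters \cite{HP} use this two-step scheme for the hard-core model on recursive graphs.

Let $a_n$ be the probability that two given corners of a level-$n$ triangle are joined inside it. They are separated by $n-1$ disjoint cutsets of four edges, so $a_n\to0$. A crossing at level $n+1$ must cross the two subtriangles containing its endpoints, so $a_{n+1}\le4a_n^2$. Hence $a_n\le e^{-c2^n}$ for some $c>0$ and all large $n$.

If $\mathcal C_x$ leaves the union of a level-$n$ triangle containing $x$ and its at most three neighbours, then it crosses one of those neighbours. This union has $O(3^n)$ vertices, and $\sum_n3^na_n<\infty$. Therefore $\chi(p)<\infty$, and every quantum spin system on the gasket satisfies \eqref{eq:zerofree} at every positive temperature.
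\end{example}

\end{document}
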